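\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
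\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Pic}{Pic}

\title{Exponential-Algebraic Closedness for Semiabelian Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the exponential-algebraic closedness conjecture for every complex semiabelian variety of dimension at most three, split or not. In arbitrary dimension we prove it for varieties whose projection to the Lie algebra is a curve, or is a hypersurface which is not a cylinder along an algebraic subgroup.

The main tool is a Picard-type argument on the transcendental curves cut out by the graph of the exponential map. The proximity functions on such a curve are bounded by applying the Ax--Schanuel theorem in residue fields of valuations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Solving exponential equations}

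\subsubsection{Exponential points}
Let $G$ be a complex semiabelian variety of dimension $n\geq 1$, written additively, with Lie algebra $LG$ and exponential map $\exp:LG\to G$. Let $V\subset LG\times G$ be a closed irreducible subvariety. An \emph{exponential point} of $V$ is a point of the form $(z,\exp z)$. We always write $X\subset LG$ for the Zariski closure of the projection of $V$.

When $G$ is a torus, exponential points are the solutions of a system of polynomial equations in $z_i$ and $e^{z_i}$. Other groups bring in the Weierstrass function $\wp$, abelian functions and, for nonsplit extensions, quotients of theta functions such as $\sigma(z+u)/\sigma(z)$.

\subsubsection{Zilber's conjecture}
For a connected algebraic subgroup $H\subset G$, let $V_H$ be the image of $V$ in $L(G/H)\times G/H$. We say that $V$ is \emph{rotund} if $\dim V_H\geq \dim G/H$ for every $H$. We say that $V$ is \emph{free} if, for every $H\neq G$, neither projection of $V_H$ is a point. Likewise $X$ is \emph{free} if it lies in no translate of $LH$ with $H\neq G$.

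\begin{conj}[Exponential-algebraic closedness]\label{EAC}
Every free and rotund $V\subset LG\times G$ has an exponential point.
\end{conj}

This is due to Zilber \cite{Zil} for tori; see \cite{Kir,BK,AKM} for other groups. Bays and Kirby \cite{BK} showed that the conjecture for all tori implies Zilber's quasiminimality conjecture for the complex exponential field. Dembner \cite{Dem} has recently shown that quasiminimality fails for some other entire functions.

\subsubsection{Known cases}
For $G=\Gm$ the conjecture is classical, see \cite{Mar}. The case $X=LG$ was proved for tori by Brownawell--Masser \cite{BM} and for abelian varieties by Aslanyan--Kirby--Mantova \cite{AKM}. Gallinaro \cite{Gal1,Gal2} treated products of a linear space with a subvariety of a torus or of an abelian variety. The work closest to ours is that of Mantova--Masser \cite{MM}, who proved the conjecture for tori when $X$ is a curve, and so completed the case $G=\Gm^2$.

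\subsection{Main results}

\subsubsection{Statements}
Our main theorem settles the conjecture in dimension three for all semiabelian varieties, including those with both a toric and an abelian part.

\begin{thm}\label{main}
Let $\dim G\leq 3$ and let $V\subset LG\times G$ be free and rotund. Then $V$ has exponential points, and their projections are Zariski dense in $X$.
\end{thm}

Much of the argument works in every dimension.

\begin{thm}\label{general}
Let $\dim G=n\geq 2$ and $\dim V\geq n$. Suppose that either
\begin{enumerate}
\item $X$ is a free curve, or
\item $X$ is a hypersurface which is not invariant under translation by $LH$ for any connected algebraic subgroup $H\neq 0$.
\end{enumerate}
Then the exponential points of $V$ project to a Zariski dense subset of $X$.
\end{thm}

We do not prove Conjecture \ref{EAC} in general, and our results do not imply quasiminimality. Remark \ref{limit} explains where the method stops.

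\subsubsection{Method}
Suppose that $X$ is a hypersurface and that the fibers $W_z$ of $V\to X$ are curves. It is easy to find $z\in X$ with
\[
\exp z=w_0-w_1+w_2-\cdots+w_{2k},\qquad w_i\in W_z,
\]
for some large $k$. We want $k=0$. To shorten the sum we tie $w_2,\dots,w_{2k}$ algebraically to $z$ and let $z,w_0,w_1$ move. The solutions form a transcendental curve, and it suffices to find a point on it where $w_1=w_0$ or $w_1=w_2$. These two conditions together support an ample divisor on the square of the completed fiber, so what we need is a Picard theorem.

Nevanlinna theory shows that a curve which misses this divisor must often be extremely close to it. By the lemma on the logarithmic derivative, its derivatives are then close as well. This produces a solution of the exponential differential equation in the residue field of a valuation, which the Ax--Schanuel theorem rules out. The exception is when $X$ is a cylinder, and in dimension three we handle that case by counting lattice points near a curve.

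The use of logarithmic derivatives to make entire curves meet divisors is classical; for semiabelian varieties see \cite{NWY}, and see \cite{Ax2} for one-parameter subgroups of abelian varieties. Our curves need not be parabolic, so we work with harmonic measure, in the spirit of \cite{Car}.

\subsection{Outline}
Section \ref{secback} recalls the results we use and treats the case $X=LG$. In \S\ref{secnev} we set up value distribution on the curves just described. We prove Theorem \ref{general}(1) in \S\ref{seccurve} and the lattice point estimate in \S\ref{secnear}. Hypersurfaces are treated in \S\ref{sechyp}, where both theorems are completed. Section \ref{secapp} contains examples.

\section{Background Results}\label{secback}

\subsection{Semiabelian varieties}\label{semiab}
Write $0\to\bT\to G\to A\to 0$ with $\bT=\Gm^t$ and $A$ abelian. The $\bT$-torsor $G\to A$ is Zariski locally trivial. Every algebraic subgroup of $G$ over an algebraically closed extension of $\C$ is defined over $\C$.

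The quotient by the maximal compact subgroup is a homomorphism $\Log:G\to\R^t$ extending $(\log|x_1|,\dots,\log|x_t|)$ on $\bT$. We have $\Log\exp z=\operatorname{Re} z^{\tor}$ for a unique complex linear map $z\mapsto z^{\tor}\in\C^t$. Together with the image $z^{\ab}\in LA$ this gives linear coordinates on $LG$. The discrete group $\Lambda=\ker\exp$ spans $LG$ over $\C$, and $\operatorname{Re} z^{\tor}$ vanishes on it.

Let $\beta$ be a meromorphic map from a complex manifold to $G$ which is holomorphic outside a smooth divisor $\tau=0$. Its composite with $G\to A$ extends across the divisor. Trivializing the torsor, we therefore have locally
\begin{equation}\label{local}
\beta=\nu(\tau)+\beta_0
\end{equation}
with $\nu:\Gm\to\bT$ a cocharacter and $\beta_0$ holomorphic.

\subsection{The Ax--Schanuel theorem}
Let $(\kappa,\partial)$ be a differential field whose field of constants $\kappa_0$ contains $\C$. For $y\in G(\kappa)$ let $\partial\log y\in LG(\kappa)$ be the logarithmic derivative, that is, the value on $\partial$ of the pullback of the Maurer--Cartan form.

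\begin{thm}[Ax {\cite{Ax1}}, see {\cite[Theorem 3.8]{Kir}}]\label{Ax}
Let $x\in LG(\kappa)$ and $y\in G(\kappa)$ satisfy $\partial x=\partial\log y$. Let $H$ be the smallest connected algebraic subgroup such that $x$ is constant modulo $LH$. Then $y$ is constant modulo $H$, and if $H\neq0$ we have
\[
\trdeg_{\kappa_0}\kappa_0(x,y)\geq\dim H+1.
\]
In particular, if $x$ is nonconstant then $y$ is not algebraic over $\kappa_0(x)$.
\end{thm}

\subsection{o-minimality}
Definable will mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. The number of isolated points of the members of a definable family is uniformly bounded \cite{DM}. We use the following once.

\begin{thm}[Pila--Wilkie {\cite{PW}}]\label{PW}
Let $Y\subset\R^m$ be definable and contain no semialgebraic arc. For every $\epsilon>0$, the number of points of $Y\cap\Z^m$ of norm at most $R$ is $O(R^\epsilon)$.
\end{thm}

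\subsection{Dominant projections}
The next lemma is proved for tori in \cite{BM} and for abelian varieties in \cite{AKM}. The same fixed point argument covers extensions.

\begin{lemma}\label{dominant}
Let $B$ be an irreducible variety and $(z,\beta):B\to LG\times G$ a morphism with $z$ dominant. Then the solutions of $\exp z=\beta$ are Zariski dense in $B$. Moreover there is a nonzero $\lambda\in\Lambda$ such that, for all large integers $k$, some solution has $z=k\lambda+O(\log k)$.
\end{lemma}

\begin{proof}
As $B$ may be replaced by any nonempty open subset, it suffices to prove the last assertion. Passing to a subvariety, assume $z$ is finite \'etale over $\{P\neq0\}$ for a polynomial $P$. Choose a nonzero $\lambda\in\Lambda$ at which the leading form of $P$ does not vanish, and coordinates with $\lambda=(1,0,\dots,0)$.

For small $\epsilon$ the region $|z_1|>1/\epsilon$, $|z_i|<\epsilon|z_1|$ $(i>1)$ avoids $P=0$. It is the product of a punctured disc and a polydisc, so a component of its preimage has coordinates $\tau=z_1^{-1/m}$ and $z_i/z_1$. After decreasing $\epsilon$, formula \eqref{local} gives a holomorphic branch of $\log\beta$ of size $O(\log k)$ on the closed ball of radius $\epsilon k/4$ about $k\lambda$. For large $k$ the map $z\mapsto k\lambda+\log\beta(z)$ sends this ball to itself, and so has a fixed point.
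\end{proof}

\section{Value distribution on exponential curves}\label{secnev}

\subsection{Exponential curves}

\begin{defn}
Let $Z$ be an irreducible variety and $(z,y):Z\to LG\times G$ a morphism. An \emph{exponential curve} in $Z$ is a one-dimensional irreducible component of the analytic set $\{y=\exp z\}$ which is Zariski dense in $Z$ and on which $z$ is nonconstant.
\end{defn}

Given such a curve, enlarge $Z$ so that it is proper over $LG\times G$. The set $\{y=\exp z\}$ is then proper over $LG$. Let $C$ be the normalization of the component containing our curve. It is a connected Riemann surface, and $z:C\to LG$ is proper.

We regard $K=\C(Z)$ as a field of meromorphic functions on $C$, and let $F$ be the algebraic closure of $\C(z)$ in $K$. Fix linear coordinates $z_1,\dots,z_n$ on $LG$. When $z_j$ is nonconstant on $C$ we put $\partial_j=d/dz_j$. For $g\in K^\times$ we put
\[
D(g)=\frac{|dg|}{|g|\,\|dz\|}.
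\]

\begin{lemma}\label{basic}
The field $K$ is stable under each $\partial_j$. If $g\in K$ is nonconstant then, for all $a\in\C$ outside a countable set, the equation $g=a$ has $O(R^{2n})$ solutions in $C$ with $\|z\|\leq R$, uniformly in $a$.
\end{lemma}

\begin{proof}
The differential of $z-\log y$ is an algebraic $LG$-valued form on $Z$. By Zariski density, a general point of $C$ is a smooth point of $Z$ at which this form has its generic rank. The fiber of $z-\log y$ through such a point is locally $C$. So the kernel of the form is an algebraic line field tangent to $C$, which proves the first claim.

Let $Q\subset LG$ be a unit cube. As $(z',y',a)$ varies in $LG\times G\times\C$, the subsets of $Z$ given by
\[
z-z'\in Q,\qquad y=y'+\exp(z-z'),\qquad g\text{ is regular and equal to }a
\]
form a definable family. Take $y'=\exp z'$. For $a$ outside a countable set, the solutions in $C$ with $z\in z'+Q$ map injectively to isolated points of this subset. Their number is thus bounded, and the ball is covered by $O(R^{2n})$ cubes.
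\end{proof}

\subsection{Characteristic functions}
Fix $o\in C$ with $dz(o)\neq0$, and define $\rho\geq0$ by
\[
\rho^2=\|z-z(o)\|^2+\|z^{\ab}-z^{\ab}(o)\|^4 .
\]
This is a sum of squared moduli of holomorphic functions, so $\log\rho$ is subharmonic. For a regular value $r$ of $\rho$, let $C_r$ be the component of $\{\rho<r\}$ containing $o$. Let $\omega_r$ be its harmonic measure at $o$, and $g_r$ its Green function with pole at $o$, extended by zero. The maximum principle gives
\begin{equation}\label{green}
g_r\leq\log(r/\rho)\quad\text{on }C_r .
\end{equation}
Let $\mu_R$ and $\cG_R$ be the averages of $\omega_r$ and $g_r$ over $r\in[R/2,R]$. For $g\in K$ write $\ord_p^\infty g$ for the order of the pole at $p$, and set
\[
m(R,g)=\int\log^+|g|\,d\mu_R,\qquad N(R,g)=\sum_{p\neq o}\cG_R(p)\ord_p^\infty g,\qquad T=m+N.
\]
By \eqref{green} the Robin constant of $C_r$ at $o$ is $O(\log r)$. Jensen's formula therefore gives
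\begin{equation}\label{FMT}
T(R,1/g)=T(R,g)+O(\log R)
\end{equation}
for $g\neq0$. For nonconstant $g$ it also gives Cartan's identity
\begin{equation}\label{cartan}
T(R,g)=\frac1{2\pi}\int_0^{2\pi}N\Big(R,\frac1{g-e^{i\theta}}\Big)d\theta+O(\log R).
\end{equation}
Implied constants may depend on $g$. As usual, $T$ is subadditive up to $O(1)$ for sums and products, and the characteristic of a root of a monic polynomial is at most the sum of those of the coefficients plus $O(1)$. In particular $T(R,g)=O(\log R)$ for $g\in F$.

\begin{lemma}\label{LLD}
For $g\in K^\times$ we have $\int\log^+D(g)\,d\mu_R=O(\log R)$.
\end{lemma}

\begin{proof}
We may assume $g$ is nonconstant. In \eqref{cartan} the points of the compact set $\{\rho\leq1\}$ contribute $O(\log R)$ by \eqref{green}, and elsewhere $\cG_R\leq\log R$. Lemma \ref{basic} thus gives $T(R,g)\leq R^{O(1)}$. By \eqref{FMT} the same bound holds for $\int|\log|g||\,d\mu_R$.

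Both sides of \eqref{green} vanish on $\partial C_r$, so $d\omega_r\leq\frac1{2\pi}|\nabla\log\rho|\,ds$. Where $\rho\geq1$ we have $|\nabla\rho|\ll\rho^{1/2}\|dz\|$. By the coarea formula, $\mu_R$ is then at most a constant times the area form of the metric $\|dz\|^2$ on $\{\rho\leq R\}$.

Write $D(g)^2=Q\cdot(1+\log^2|g|)$. The measure $|a|^{-2}(1+\log^2|a|)^{-1}d\operatorname{Area}(a)$ on $\C$ is finite, so Lemma \ref{basic} gives $\int Q\,d\mu_R=O(R^{2n})$. By concavity of the logarithm,
\[
\int\log^+D(g)\,d\mu_R\leq\tfrac12\log\Big(1+\int Q\,d\mu_R\Big)+\log\Big(1+\int|\log|g||\,d\mu_R\Big)=O(\log R).\qedhere
\]
\end{proof}

\begin{lemma}\label{growth}
Let $\C\subset E\subset K$ be a field with $y\in G(E)$. Then there are $f_1,\dots,f_l\in E$ such that $\sum_iT(R,f_i)\gg R$ for large $R$.
\end{lemma}

\begin{proof}
Embed $A$ in a projective space. The flat metric is bounded by a multiple of the Fubini--Study metric. Green's formula therefore bounds $\int\|z^{\ab}\|^2d\mu_R$ by $O(\sum T(R,f_i)+\log R)$, where the $f_i$ are affine coordinates of the image of $y$ in $A$.

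Next, cover $A$ by finitely many compact sets, each contained in a Zariski open set which trivializes $G\to A$. Over each of them, $\Log y$ differs by a bounded amount from the logarithms of the moduli of the toric coordinates of $y$. These coordinates belong to $E^\times$ whenever the open set meets the image of $C$. Including them among the $f_i$, we obtain
\[
I:=\int\big(\|\operatorname{Re} z^{\tor}\|+\|z^{\ab}\|^2\big)d\mu_R\ll\sum_iT(R,f_i)+\log R .
\]

Kolmogorov's inequality \cite[Theorem 4.2]{Dur}, applied on the universal cover of $C_r$, says that $\int|f|^{1/2}d\omega_r\ll(\int|\operatorname{Re} f|\,d\omega_r)^{1/2}$ for holomorphic $f$ with $f(o)=0$. Since $\rho\geq R/2$ on the support of $\mu_R$,
\[
R^{1/2}\ll\int\big(1+\|z^{\tor}\|^{1/2}+\|z^{\ab}\|\big)d\mu_R\ll(1+I)^{1/2}.\qedhere
\]
\end{proof}

\subsection{A valuative criterion}

\begin{defn}
Let $F\subset E\subset K$ be a field. A valuation ring $\cO$ of $K$ is \emph{$E$-admissible} if it contains $E$ and if, for some $j$, it contains $\partial_jz_1,\dots,\partial_jz_n$ and $\partial_jg/g$ for every $g\in K^\times$.
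\end{defn}

Both $\cO$ and its maximal ideal are then stable under $\partial_j$. The residue field $\kappa$ is thus a differential field, and it contains $E$ as a subfield. The reduction $\bar z$ is nonconstant, because $\partial_jz_j=1$. If the image of $y$ in a quotient $G'$ of $G$ lies in $G'(\cO)$, then its reduction $\bar y$ satisfies $\partial\log\bar y=\partial\bar z$ in $LG'$, so Theorem \ref{Ax} applies. Note that nonconstant elements of $E$ may become constants of $\kappa$.

\begin{lemma}\label{criterion}
Let $\phi,h_1,\dots,h_l\in K$. Suppose that $\phi$ lies in every $E$-admissible valuation ring which contains all the $h_i$. Then there are an integer $N$ and finitely many $s_i\in E$ and $f_i\in K^\times$ such that, on $C$,
\[
|\phi|\leq\Big(2+\sum|s_i|+\sum|h_i|+\sum D(f_i)\Big)^N .
\]
\end{lemma}

\begin{proof}
The integral closure of a subring of $K$ is the intersection of the valuation rings containing it. So for each $j$, the function $\phi$ is integral over the ring generated by $E$, the $h_i$, the $\partial_jz_i$ and the $\partial_jg/g$. An equation of integral dependence involves finitely many generators. It gives the bound wherever $|dz_j|$ is the largest of the $|dz_i|$, since there $|\partial_jz_i|\leq1$ and $|\partial_jg/g|\ll D(g)$.
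\end{proof}

Such a bound controls both the proximity function and the poles lying over a given hypersurface.

\begin{lemma}\label{estimate}
Fix a polynomial $P$ with $P(z)\neq0$ in $K$, a linear form $\xi$ in $z$ which is nonconstant on $C$, an integer $N$, and finitely many $s_i\in K$, $f_i\in K^\times$. Let $\Xi_R\subset\C$ be finite sets with elements of size $O(R)$, whose elements within distance $1$ of $\xi(o)$ lie in a fixed finite set. Suppose that on $\{\rho\leq R\}$
\[
|\phi|\leq\Big(R+\sum|s_i|+\sum D(f_i)\Big)^N\prod_{\xi'\in\Xi_R}\max\big(1,|\xi-\xi'|^{-1}\big)^N .
\]
Then
\[
m(R,\phi)+\sum_{\substack{p\neq o\\ P(z(p))=0}}\cG_R(p)\ord_p^\infty\phi\ \ll\ (1+\#\Xi_R)\log R+\sum T(R,s_i).
\]
\end{lemma}

\begin{proof}
Jensen's formula gives $T(R,1/(\xi-\xi'))=O(\log R)$ uniformly for $\xi'\in\Xi_R$. With Lemma \ref{LLD} this bounds $m(R,\phi)$. If $z-z(p)$ vanishes to order $e$ at $p$, then $D(f_i)$ has a pole of order at most $e$ there. If moreover $P(z(p))=0$, then $e\leq\ord_pP(z)$. At such a point with $\cG_R(p)>0$ we therefore have
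\[
\ord_p^\infty\phi\leq N\Big(\ord_pP(z)+\sum\ord_p^\infty s_i+\sum_{\xi'}\ord_p(\xi-\xi')\Big).
\]
Multiply by $\cG_R(p)$, sum, and apply \eqref{FMT} to $P(z)$.
\end{proof}

\section{Projection to a curve}\label{seccurve}

\begin{proof}[Proof of Theorem \ref{general}(1)]
There is nothing to prove if $V=X\times G$, so let $V$ be a divisor in $Z=X\times G$. Suppose it has only finitely many exponential points. By Theorem \ref{Ax} and freeness, the graph of $\exp|_X$ is Zariski dense in $Z$. It is thus an exponential curve, with $C$ the normalization of $X$, $F=\C(X)$ and $K=F(G)$.

The map $\Pic(A_F)\to\Pic(G_F)$ is surjective, so $V_F$ is the divisor of a section $s$ of a line bundle pulled back from $A_F$. Decompose $s=\sum s_\chi$ into nonzero eigenvectors for $\bT$. If there are at least two terms, put $\phi=s_\chi/s$ for one of them. Otherwise $V_F$ is the pullback of a nonzero effective divisor on $A_F$. Twice that divisor is base point free, and we let $\phi$ be a nonconstant function on $A_F$ with poles only along it. In both cases $\phi\in K\setminus F$, and its poles in $G_F$ lie in $V_F$.

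\begin{claim}
The function $\phi$ lies in every $F$-admissible valuation ring $\cO$.
\end{claim}

The image $y^{\ab}$ of $y$ lies in $A(\cO)$. Trivialize the torsor and the line bundle near its reduction, so that $s(y)=\sum a_\chi(y^{\ab})\chi(y)$ with $a_\chi$ regular. The characters $\chi$ with $\chi(y)\in\cO^\times$ form a saturated subgroup; let $\bT'$ be their common kernel. Then $y$ gives a point of $(G/\bT')(\cO)$, with reduction $\bar y$.

Since $\bar z$ is nonconstant, it is generic on $X$ over the constants of the residue field. By freeness and Theorem \ref{Ax}, the point $\bar y$ is generic in $G/\bT'$ over $F$. Choose a character $\chi_0$ occurring in $s$ for which $\chi_0(y)$ has least valuation. Then $s(y)/\chi_0(y)$ reduces to the value at $\bar y$ of a nonzero function on $(G/\bT')_F$, so it is a unit. The claim follows in both cases.

Lemmas \ref{criterion} and \ref{LLD} now give $m(R,\phi)=O(\log R)$. By assumption $\phi$ has finitely many poles on $C$, so $T(R,\phi)=O(\log R)$. As $C$ is an affine algebraic curve, there is $c>0$ such that $\cG_R(p)\geq c\log R-O_p(1)$ for every $p$. By \eqref{cartan} and Fatou's lemma, $\phi$ takes almost every value of modulus one only finitely often. The big Picard theorem then gives $\phi\in F$, a contradiction.
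\end{proof}

\section{Near misses along a curve}\label{secnear}

In this section $M$ is a semiabelian surface with period group $\Lambda$, and $X_0\subset LM$ is a free irreducible curve. Fix a linear form $\ell$ on $LM$ such that $\|\zeta\|\ll1+|\ell(\zeta)|$ on $X_0$.

Embed $M$ in a projective space with $0=[1:0:\dots:0]$. Let $h_i=x_i/x_0$ be the affine coordinates and put $|v|=\min(1,\max_i|h_i(v)|)$ for $v\in M$, with $|v|=1$ if $x_0(v)=0$. Thus $|\exp\delta|\asymp\min(1,\dist(\delta,\Lambda))$.

The next lemma says that an overdetermined system on $X_0$ has few approximate solutions. The spacing argument is of the kind used by Jarn\'ik \cite{Jar} for lattice points on convex curves.

\begin{lemma}\label{sparse}
There is an unbounded set $\cR_0\subset[2,\infty)$, depending only on $M$ and $X_0$, with the following property. Let $Y$ be a smooth projective curve and $(\zeta,\beta):Y\dashrightarrow X_0\times M$ a rational map with $\zeta$ nonconstant. Put $\xi=\ell(\zeta)$, and let $r_0>0$. Then there are $c,N>0$ and, for $R\in\cR_0$, sets $\Xi_R$ of $O(R^{1-c})$ complex numbers of size $O(R)$, such that
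\begin{equation}\label{nearineq}
|\exp\zeta-\beta|\geq R^{-N}\prod_{\xi'\in\Xi_R}\min(1,|\xi-\xi'|)^N
\end{equation}
wherever $(\zeta,\beta)$ is defined and $\|\zeta\|+\|\zeta^{\ab}\|^2\leq R$. The elements of $\Xi_R$ of modulus at most $r_0$ do not depend on $R$.
\end{lemma}

\begin{proof}
\emph{Step 1: the set $\cR_0$.} If $X_0$ is not a line, take $\cR_0=[2,\infty)$. Suppose $X_0$ is a translate of a complex line $L$ through $0$. Let $\Lambda_R$ be generated by the $\lambda\in\Lambda$ with $\|\lambda\|\leq R^2$ and $\dist(\lambda,L)\leq R^{-10}$.

Any three generators of $\Lambda_R+\Lambda_{2R}$ span a parallelepiped of volume $O(R^{-6})$, so this group has rank at most two for large $R$. Suppose $\Lambda_{2^j}$ has rank two for all large $j$. Then its real span is eventually constant. A unit vector in this span is a combination of two generators with coefficients $O(R^2)$, so the span is $L$. Hence $\exp L$ is a compact, and therefore algebraic, subgroup of dimension one, contrary to freeness. If $M$ is not a torus we let $\cR_0$ consist of the $R=2^j$ for which $\Lambda_R$ has rank at most one.

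If $M=\Gm^2$ then $\Lambda=2\pi i\Z^2$, and complex determinants show that $\Lambda_R+\Lambda_{2R}$ has rank at most one for large $R$. As above, if $\Lambda_{2^j}\neq0$ for all large $j$ then $L$ is rational, contrary to freeness. We let $\cR_0$ consist of the $R=2^j$ with $\Lambda_R=0$.

\emph{Step 2: reduction to counting.} Fix a large $r_1>r_0$. By Theorem \ref{Ax}, $\exp\zeta-\beta$ is not identically zero. On the compact set $|\xi|\leq2r_1$ it has finitely many zeros, each of finite order, so \eqref{nearineq} holds there with a fixed finite set.

The rest of the $\xi$-plane is covered by the four half-planes $\operatorname{Re}(i^j\xi)\geq r_1$. Over each of them $Y$ splits into finitely many branches, which we treat separately. On a branch, $\delta=\zeta-\log\beta$ is a holomorphic function of $\xi$. By \eqref{local} its derivative is a convergent Puiseux series in $1/\xi$, tending to a vector $e$ with $\ell(e)=1$. For $r_1$ large, $\delta$ is therefore bi-Lipschitz on the half-plane.

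Let $N_1$ be large. Let $\cL$ be the set of $\lambda\in\Lambda$ such that $\|\delta-\lambda\|\leq R^{-N_1}$ somewhere on the compact part of the branch where $\|\zeta\|+\|\zeta^{\ab}\|^2\leq R$. For $\lambda\in\cL$ let $\xi_\lambda$ minimize $\|\delta-\lambda\|$ on this part. There
\[
2\|\delta(\xi)-\lambda\|\geq\|\delta(\xi)-\delta(\xi_\lambda)\|\gg|\xi-\xi_\lambda| .
\]
So \eqref{nearineq} holds once the $\xi_\lambda$ are put in $\Xi_R$. It remains to show that $\#\cL=O(R^{1-c})$.

If $e^{\ab}\neq0$, put $u=\ell$ and $d=2$. In this case $\xi_\lambda=O(R^{1/2})$, so the numbers $u(\lambda)$ lie in a disc of radius $O(R^{1/2})$. If $e^{\ab}=0$, let $u$ be a component of $\zeta\mapsto\zeta^{\tor}$ with $u(e)\neq0$, and put $d=1$. Then the $u(\lambda)$ lie in a segment of the imaginary axis of length $O(R)$.

In both cases $x=u(\delta)$ is a bi-Lipschitz parameter on the branch, and we write $\delta=\gamma(x)$. The function $\gamma$ continues to a disc of radius $\gg|x|$ about each point. The numbers $u(\lambda)$, $\lambda\in\cL$, are at mutual distance $\gg1$, and $\gamma(u(\lambda))=\lambda+O(R^{-N_1})$.

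\emph{Step 3: the case $\gamma''\not\equiv0$.} There are $m\geq2$ and $b>0$ such that $\gamma'=e/u(e)+O(|x|^{-1/m})$, and some coordinate of $\gamma''$ is asymptotic to a nonzero multiple of $x^{-b}$. Take $N_1>b$ and put $J=R^{1/(4m)}$. Discard the $O(J^{2m})=O(R^{1/2})$ elements with $|u(\lambda)|\leq J^m$, and cover the remaining $u(\lambda)$ by $O(R/J^d)$ discs or segments of diameter $J$.

Within one piece, the differences $\lambda-\lambda'$ lie within $O(1)$ of a real $d$-dimensional ball of radius $O(J)$. So they take $O(J^d)$ values. We claim that the nonzero differences are distinct. Suppose $\lambda_1-\lambda_2=\lambda_3-\lambda_4\neq0$ with $\lambda_1\neq\lambda_3$, and put $x_i=u(\lambda_i)$. Then
\[
\gamma(x_1)-\gamma(x_2)-\gamma(x_3)+\gamma(x_4)=O(R^{-N_1}).
\]
The left side is $(x_1-x_2)(x_1-x_3)$ times an average of $\gamma''$ over the parallelogram with vertices $x_i$. It therefore has norm $\gg R^{-b}$, which is impossible for large $R$. Each piece thus contains $O(J^{d/2})$ points, and $\#\cL\ll R^{1/2}+RJ^{-1/2}$.

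\emph{Step 4: the case $\gamma''\equiv0$.} Let $\ell_0\neq0$ be a linear form killing $e$. Then $d\ell_0(\zeta)=d\ell_0(\log\beta)$ has at most simple poles on $Y$, so $\ell_0(\zeta)$ is constant. Thus $X_0$ is a translate of $L=\C e$. For $N_1>10$ and large $R$, differences of elements of $\cL$ lie in $\Lambda_R$.

If $M$ is a torus this gives $\#\cL\leq1$. Otherwise the toric part of $M$ has dimension at most one, so $e^{\ab}\neq0$ by freeness. Then $\cL$ lies on a real line and in a ball of radius $O(R^{1/2})$, so $\#\cL=O(R^{1/2})$.
\end{proof}

\section{Projection to a hypersurface}\label{sechyp}

\subsection{Setup}\label{setup}
Let $X$ be a hypersurface, and let $W$ be a closed irreducible curve in the geometric generic fiber of $V\to X$. Let $S\subset G$ be the connected algebraic subgroup generated by $W-W$.

Spreading out, we find a smooth irreducible affine variety $B$ with a dominant quasi-finite map $z:B\to X$, and a smooth projective family of irreducible curves $\overline{\cW}\to B$. It has finitely many disjoint sections $q$, the \emph{punctures}. On their complement $\cW$ there is a morphism $w:\cW\to G$ with $(z,w)(\cW)\subset V$. On each fiber, $w$ is the normalization of a closed curve $W_b\subset G$. We use the same letter for a point of $\cW$ and its image in $G$.

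The tangent directions of $W$ span $LS$. After shrinking $B$ this holds in every fiber, so each $W_b-W_b$ generates $S$. Let $\beta:B\to G/S$ be the image of $W_b$.

If $t$ is a local equation of a puncture $q$, then by \eqref{local} there is a nonzero cocharacter $\nu_q$ such that $w-\nu_q(t)$ extends across $q$. Let $\bT_q$ be its image. We have $\bT_q\subset S$, since $w$ is constant modulo $S$ on fibers. The map $w$ modulo $\bT_q$ has a value $\beta_q:B\to G/\bT_q$ along $q$.

\begin{prop}\label{hyper}
Suppose that $X$ is not invariant under $LS$, and that one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $X$ is not invariant under $L\bT_q$ for any puncture $q$.
\item $n=3$, $X$ is free, and either $S=G$ or $\beta$ is nonconstant.
\end{enumerate}
Then the $b\in B$ with $\exp z(b)\in W_b$ are Zariski dense.
\end{prop}

Since $B$ may be shrunk, it suffices to find one such $b$. We shrink $B$ so that, for every $b\in B$,
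\begin{equation}\label{noline}
z(b)+LS\not\subset X,\qquad z(b)+L\bT_q\not\subset X\ \text{ unless $X$ is $L\bT_q$-invariant}.
\end{equation}

If (a) fails we say we are in the \emph{cylindrical case}. A free surface $X$ is invariant under $LH$ for at most one connected subgroup $H\neq0$, so there is then a unique such $H$, and it equals some $\bT_q$. We write $\pi$ for the projection to $M=G/H$ and for its differential. Then $X=\pi^{-1}(X_0)$ for a free curve $X_0\subset LM$, and $H\subsetneq S$.

\subsection{A decoupled case}
We first treat the cylindrical case in which $\dim S=2$ and $\beta$ is algebraic over $\C(\pi z)$. Let $Y$ be the smooth projective curve whose function field is the algebraic closure of $\C(\pi z)$ in $\C(B)$. The general fibers $B_\eta$ of $B\dashrightarrow Y$ are irreducible curves, and $\zeta=\pi z$ and $\beta$ are defined on $Y$.

Apply Lemma \ref{dominant} to the group $G/S$ and an open subset of $Y$. We obtain points $\eta_k\in Y$ at which $\exp\zeta$ maps to $\beta$. They tend to poles of $\zeta$, they satisfy $\|\zeta(\eta_k)\|\leq k^{O(1)}$, and $\gg J/\log J$ of those with $k\leq J$ are distinct.

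\begin{claim}
Suppose that $\bT_q=H$ and that $\beta_q$ factors through $Y$. Then only $O(J^{1/2})$ of the distinct points $\eta_k$ with $k\leq J$ satisfy $\exp\zeta=\beta_q$.
\end{claim}

\begin{proof}
Cover punctured neighborhoods of the poles of $\zeta$ by finitely many sectors. On each, a branch of $\delta=\zeta-\log\beta_q$ is definable by \eqref{local}, and has fibers of bounded size. The points in question give elements of the period group of $M$ in the image of $\delta$, of norm $J^{O(1)}$. By Theorem \ref{PW} it suffices to show that this image contains no semialgebraic arc.

If it did, we would have $\trdeg_\C\C(\delta)=1$, and so $\trdeg_\C\C(\log\beta_q,\beta_q)\leq2$. Now $\beta_q$ lifts $\beta$, so it is nonconstant. By Theorem \ref{Ax} it is then constant modulo a one-dimensional subgroup $M'$. Modulo $LM'$, the map $\delta$ is $\zeta$ plus a constant, a nonconstant algebraic function on $Y$. Hence $\delta$, and so $\log\beta_q$, is algebraic on $Y$. This contradicts Theorem \ref{Ax}.
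\end{proof}

Every other $\beta_q$ with $\bT_q=H$ is nonconstant on all but finitely many fibers $B_\eta$. We can therefore fix $\eta=\eta_k$, outside any given finite set, such that $\exp\zeta(\eta)\neq\beta_q(b)$ for general $b\in B_\eta$ and all $q$ with $\bT_q=H$.

The curve $\pi(W_b)$ is dense in a coset of $S/H$ which contains $\exp\zeta(\eta)$. This point is thus the image of a point of $\overline{\cW}_b$. That point is not a puncture: $\pi\circ w$ extends across $q$ only if $\bT_q=H$, and then takes the value $\beta_q(b)$. So over a curve dominating $B_\eta$ there is a section $w$ of $\cW$ with $\pi(w)=\exp\zeta(\eta)$.

Choose $z_0\in LG$ above $\zeta(\eta)$. Then $z-z_0$ is a nonconstant map to $LH$, and $w-\exp z_0$ is a map to $H$. Lemma \ref{dominant} for $H$ gives a point with $\exp z=w$, as required.

From now on we exclude this case. In the cylindrical case with $\dim S=2$ we may therefore shrink $B$ so that
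\begin{equation}\label{coupled}
(\pi z,\beta):B\to X_0\times G/S\quad\text{is quasi-finite.}
\end{equation}

\subsection{Alternating sums}
Since $X$ is not $LS$-invariant, it dominates $L(G/S)$. By Lemma \ref{dominant}, or trivially if $S=G$, there is $b\in B$ with $\exp z(b)\in W_b+S$. Every element of $S$ is a finite sum of differences of points of $W_b$. Hence
\begin{equation}\label{sum}
\exp z(b)=w_0-w_1+w_2-\cdots+w_{2k},\qquad w_i\in\cW_b,
\end{equation}
for some $k$. Take $k$ minimal over all $b\in B$. We assume $k\geq1$ and derive a contradiction.

Let $p_0$ be a solution of \eqref{sum}, lying over $b_0\in B$. It is a point of the $(2k+1)$-fold fiber power of $\cW$ over $B$, a smooth variety of dimension $n+2k$. Let $y$ be the morphism to $G$ given by the alternating sum.

For each $i\geq2$ choose a function $u_i$ on a Zariski neighborhood of $w_i(p_0)$ in $\cW$ which vanishes at that point and whose zero set is quasi-finite over $B$. In the cylindrical case with $S=G$ we impose one more condition. Let $\Sigma$ be the set of $w\in\cW_b$, with $\pi z(b)=\pi z(b_0)$, such that $\pi(w)-\beta_q(b)$ stabilizes the closure of $\pi(W_b)$ for some $q$ with $\bT_q=H$. This closure is a curve whose differences generate $M$, so its stabilizer is finite. Thus $\Sigma$ is constructible of dimension at most one. We require that $u_2$ not vanish identically on any curve component of $\overline\Sigma$ through $w_2(p_0)$.

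The $2k-1$ equations $u_i(w_i)=0$ and the $n$ equations $y=\exp z$ define a germ of positive dimension at $p_0$. Among the irreducible subvarieties $Z\ni p_0$ of $\{u_i(w_i)=0,\ i\geq2\}$ in which $\{y=\exp z\}$ has positive dimension at $p_0$, choose one of least dimension. By minimality this germ has dimension one, and each of its branches is Zariski dense in $Z$. Fix a branch.

The map $z$ is nonconstant on it. Otherwise $b,w_2,\dots,w_{2k}$ and $g=w_0-w_1$ would be constant while $w_0$ and $w_1$ vary. Then $W_b+g=W_b$, and replacing $w_0-w_1+w_2$ by $w_2+g\in W_b$ would shorten \eqref{sum}.

We thus have an exponential curve, and we use the notation $C,K,F$ of \S\ref{secnev}. The points $b$ and $w_2,\dots,w_{2k}$ are defined over $F$, and on $C$
\begin{equation}\label{onC}
\exp z=y=w_0-w_1+w_2+a,\qquad a\in G(F).
\end{equation}
By minimality of $k$ we have $w_1\neq w_0$ and $w_1\neq w_2$ in $\overline{\cW}_b(K)$.

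There is a polynomial $P$, with $P(z)\neq0$ in $K$, such that $b$ and the $w_i$ with $i\geq2$ take values in $B$ and $\cW$ wherever $P(z)\neq0$. We call such points of $C$ \emph{good}. We are free to replace $P$ by a multiple, so that any finitely many objects defined over $F$ spread out over the good points. At a good point, $w_0$ and $w_1$ take values in $\overline{\cW}$.

\begin{lemma}\label{miss}
Let $p\in C$ be good. Then $w_1(p)\neq w_2(p)$. If $w_0(p)=w_1(p)$, then this point lies on a puncture, and for a local equation $t$ of the puncture
\[
\ord_p\big(t(w_0)-t(w_1)\big)\leq\ord_pt(w_1).
\]
\end{lemma}

\begin{proof}
If $w_1(p)=w_2(p)$, then \eqref{onC} shows that $w_0(p)\in\cW$ and $\exp z=w_0+a$ at $p$. This is a shorter sum. If $w_0(p)=w_1(p)$ and the conclusion fails, then either this point lies in $\cW$ or $t(w_0)/t(w_1)\to1$. In both cases $w_0-w_1\to0$ in $G$, so $\exp z=w_2+a$ at $p$, again a shorter sum.
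\end{proof}

\subsection{Slow functions}
In the cylindrical case, fix $c_0$ such that $\|\pi z\|+\|(\pi z)^{\ab}\|^2\leq c_0R$ on $\{\rho\leq R\}$ for $R\geq1$. From now on $R$ tends to infinity through values with $c_0R\in\cR_0$, where $\cR_0$ is given by Lemma \ref{sparse}. In case (a) we put no restriction on $R$.

Call $g\in K$ \emph{slow} if $T(R,g)=o(R)$. The slow functions form a field $E\supset F$ which is algebraically closed in $K$. We will show that $w_1$, and then $w_0$, is defined over $E$.

\begin{lemma}\label{first}
The point $w_1$ is defined over $E$.
\end{lemma}

\begin{proof}
By Riemann--Roch there is a nonconstant function on the $F$-curve $\overline{\cW}_b$ whose only pole is $w_2$. Let $\phi\in K$ be its value at $w_1$. It suffices to show that $\phi$ is slow. By Lemma \ref{miss} it has no poles at good points.

\emph{Step 1: valuations.} Let $\cO$ be an $F$-admissible valuation ring with $\phi\notin\cO$, and let $\kappa_0$ be the constants of its residue field. Then $w_1$ reduces to $w_2$. Since $F\subset\cO$, the point $\bar z$ satisfies the same polynomial equations over $\C$ as $z$. So for any subgroup $H'$,
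\begin{equation}\label{spec}
\bar z+LH'\subset X\quad\Longrightarrow\quad z(b_0)+LH'\subset X .
\end{equation}

Suppose first that the reduction $\bar w_0$ is not a puncture. Then $y\in G(\cO)$ and $\bar y=\bar w_0+a$. Let $H'\neq0$ be the smallest connected subgroup with $\bar z$ constant modulo $LH'$. As $a$ and $b$ are algebraic over $\C(\bar z)$, Theorem \ref{Ax} gives
\[
\dim H'+1\leq\trdeg_{\kappa_0}\kappa_0(\bar z,\bar y)\leq\trdeg_{\kappa_0}\kappa_0(\bar z)+1\leq\dim H'+1 .
\]
Hence $\bar z$ is generic in a coset of $LH'$, so that $\bar z+LH'\subset X$, and $\bar w_0$ is generic on $W_b$ over $\kappa_0(\bar z)$. But $\bar y$ is constant modulo $H'$. So $W_b$ maps to a point of $G/H'$, that is, $S\subset H'$. By \eqref{spec} this contradicts \eqref{noline}.

Therefore $\bar w_0$ is a puncture $q$. The image of $y$ in $G/\bT_q$ is then an $\cO$-point with reduction $\beta_q(b)+a$, which is algebraic over $\C(\bar z)$. Let $H'\supset\bT_q$ be the smallest connected subgroup with $\bar z$ constant modulo $LH'$. Then
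\[
\trdeg_{\kappa_0}\kappa_0(\bar z)\geq\dim H'.
\]
This follows from Theorem \ref{Ax} for $G/\bT_q$ if $H'\neq\bT_q$, and from the nonconstancy of $\bar z$ otherwise. Again $\bar z+LH'\subset X$. By \eqref{spec} and \eqref{noline} we are in the cylindrical case and $\bT_q=H$. As $X$ is a free surface, $H'=H$.

In case (a) there is thus no such $\cO$. Lemmas \ref{criterion} and \ref{estimate}, with $\Xi_R$ empty, give $T(R,\phi)=O(\log R)$, and we are done.

\emph{Step 2: resonant punctures.} In the cylindrical case, call $q$ \emph{resonant} if it arises as above from some $\cO$. Put
\[
\beta_q'=\beta_q(b)+\pi(a)\in M(F),\qquad v_q=\pi(y)-\beta_q'\in M(K).
\]
Then $v_q$ reduces to $0$ for every such $\cO$. Also $\pi z$ and $\beta'_q$ reduce to constants, while $z$ does not. Since $\kappa_0$ is algebraically closed in the residue field,
\begin{equation}\label{drop}
\trdeg_\C\C(\pi z,\beta_q')<\trdeg_\C F\leq2 .
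\end{equation}

We claim that $\pi z$ is nonconstant on $C$. Suppose it is constant. If $\dim S=2$, then $\beta(b)$ is the image of $\exp z$ in $G/S$, so it too is constant. By \eqref{coupled} so is $b$, which is absurd.

Now suppose $S=G$. We have $\trdeg_\C F=1$, so $\beta'_q$ is constant by \eqref{drop}. Then $v_q=\exp(\pi z)-\beta_q'$ is constant, hence zero. By \eqref{onC} this says
\[
\pi(w_1)-\pi(w_0)=\pi(w_2)-\beta_q(b)\in M(F).
\]
By Theorem \ref{Ax}, $y$ is not defined over $F$. So one of $\pi(w_0),\pi(w_1)$, and therefore each of them, is generic on $\pi(W_b)$ over $F$. The right side thus stabilizes the closure of $\pi(W_b)$, and $w_2$ maps $Z$ into $\overline\Sigma\cap\{u_2=0\}$. The point $w_2(p_0)$ is isolated in this set, so $b$ is constant, which is again absurd.

\emph{Step 3: the estimate.} By the claim and \eqref{drop}, for resonant $q$ the field $\C(\pi z,\beta'_q)$ is the function field of a curve $Y_q$, to which Lemma \ref{sparse} applies.

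For each resonant $q$ choose one of the coordinates $h_i$ of \S\ref{secnear} with $h_i(v_q)\neq0$ in $K$. An $F$-admissible valuation ring containing all the chosen $1/h_i(v_q)$ must contain $\phi$, since otherwise some $v_q$ reduces to $0$. Apply Lemma \ref{criterion} to each of the finitely many choices, and at each point of $C$ use the best one. This gives
\[
|\phi|\leq\Big(2+\sum|s_i|+\sum_{q\text{ resonant}}|v_q|^{-1}+\sum D(f_i)\Big)^N,\qquad s_i\in F.
\]
We bound each $|v_q|^{-1}$ on $\{\rho\leq R\}$ by Lemma \ref{sparse}, with $\xi=\ell(\pi z)$ and $r_0=|\xi(o)|+1$. Lemma \ref{estimate} then gives $T(R,\phi)=O(R^{1-c}\log R)$ for some $c>0$.
\end{proof}

\begin{lemma}\label{second}
The point $w_0$ is defined over $E$.
\end{lemma}

\begin{proof}
On the $F$-surface $\overline{\cW}_b\times\overline{\cW}_b$ let $\Delta$ be the diagonal and $\Delta'=\overline{\cW}_b\times\{w_2\}$. By the Nakai--Moishezon criterion, $\Delta+m\Delta'$ is ample for large $m$. The complement $U$ of $\Delta\cup\Delta'$ is therefore affine, and $(w_0,w_1)\in U(K)$. It suffices to show that the value $\psi$ at $(w_0,w_1)$ of any regular function on $U$ is slow.

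Let $\cO$ be an $E$-admissible valuation ring with $\psi\notin\cO$. Then $(w_0,w_1)$ reduces to a point of $\Delta\cup\Delta'$. By Lemma \ref{first}, $w_1$ and $w_2$ are distinct points of $\cW_b(E)$, so they remain distinct in the residue field. Hence $w_0$ reduces to $w_1$, and $y$ reduces to $w_2+a\in G(F)$. This is algebraic over $\C(\bar z)$, contradicting Theorem \ref{Ax}.

Lemmas \ref{criterion} and \ref{estimate} now show that $m(R,\psi)$ is $o(R)$, as is the contribution to $N(R,\psi)$ of the points which are not good.

For each puncture $q$ choose a rational function $t_q$ on $\overline{\cW}_b$ with a simple zero at $q$ which is finite and nonzero at $w_1$. We may assume that it is a local equation of $q$ over the good points. By Lemma \ref{miss}, at a good point $p$ we have
\[
\ord_p^\infty\psi\ll\sum_q\ord_p^\infty\big(1/t_q(w_1)\big).
\]
The functions $1/t_q(w_1)$ are slow, so the good points also contribute $o(R)$.
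\end{proof}

\begin{proof}[Proof of Proposition \ref{hyper}]
Lemmas \ref{first} and \ref{second} give $y\in G(E)$, which contradicts Lemma \ref{growth}. Hence $k=0$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{general}(2)]
As $\dim V>\dim X$, the geometric generic fiber of $V\to X$ contains a curve $W$. Proposition \ref{hyper}(a) applies to it.
\end{proof}

One configuration in dimension three is not covered directly by Proposition \ref{hyper}. For it we need a density statement in dimension two.

\begin{prop}\label{dense}
Let $M$ be a semiabelian surface and $V_0\subset LM\times M$ a free irreducible surface whose projection $X_0$ to $LM$ is a curve. Then exponential points are Zariski dense in $V_0$.
\end{prop}

\begin{proof}
Let $U\subset V_0$ be a nonempty open set. Choose a nonzero $h\in\C(V_0)$ which vanishes at the finitely many places of $\C(V_0)/\C(X_0)$ that are not centered in $U$. For $G'=M\times\Gm$, let $V'\subset LG'\times G'$ be the closure of
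\[
\big\{\big((\zeta,s),(v,s\,h(\zeta,v))\big)\ :\ (\zeta,v)\in V_0\text{ general},\ s\in\C^\times\big\}.
\]
Then $V'$ is free, and its projection to $LG'$ is $X_0\times\C$. Every point of $V'$ over a general $(\zeta,s)$ maps into $U$.

The generic fiber of $V'$ is a curve whose image in $M$ is again a curve. So its group $S$ is not $\Gm$, which is the only nonzero connected subgroup whose Lie algebra preserves $X_0\times\C$. By freeness, $\beta$ is nonconstant unless $S=G'$. Proposition \ref{hyper}(b) gives an exponential point of $V'$ over a general $(\zeta,s)$, and hence one in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Rotundity gives $\dim V\geq n$, and freeness gives $\dim X\geq1$. If $\dim X=n$ we apply Lemma \ref{dominant}, and if $\dim X=1<n$ we apply Theorem \ref{general}(1). This leaves $n=3$ and $\dim X=2$.

Take an irreducible component of the geometric generic fiber of $V\to X$, and let $S$ be the group generated by its differences. Any finite subset of the component lies on an irreducible curve inside it, so it contains a curve $W$ whose differences generate $S$. As $V$ is free, $\beta$ is nonconstant unless $S=G$. If $X$ is not $LS$-invariant, Proposition \ref{hyper}(b) finishes the proof.

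Suppose $X$ is $LS$-invariant. By freeness $\dim S=1$, so the generic fiber is a union of cosets of $S$, and $V$ is invariant under $0\times S$. Let $V_0$ be the closure of $V_S$. It is dominated by the surface $B$, so by rotundity it is a surface and $B\to V_0$ is generically finite. It is free, and projects to the curve $X/LS$.

By Proposition \ref{dense}, a Zariski dense set of $b\in B$ maps to exponential points of $V_0$. For such $b$ we have $\exp z(b)\in W_b+S=W_b$.
\end{proof}

\section{Applications}\label{secapp}

\subsection{Exponential and elliptic functions}
Theorem \ref{general} solves mixed systems in any number of variables.

\begin{cor}
Let $\wp_1,\dots,\wp_m$, $m\geq1$, be the Weierstrass functions of pairwise nonisogenous elliptic curves. Let $P\in\C[z_0,\dots,z_m]$ be irreducible and involve every variable, and let $Q_1,\dots,Q_m\in\C[z_0,\dots,z_m,u]$ be arbitrary. Then the solutions of
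\[
P(z)=0,\qquad\wp_i(z_i)=Q_i(z,e^{z_0})\quad(1\leq i\leq m)
\]
are Zariski dense in $\{P=0\}$.
\end{cor}

\begin{proof}
Let $G=\Gm\times E_1\times\cdots\times E_m$, with coordinate $u$ on $\Gm$ and Weierstrass coordinate $x_i$ on $E_i$. The equations $P(z)=0$ and $x_i=Q_i(z,u)$ define a closed subset of $LG\times G$ which is finite and surjective over $\{P=0\}\times\Gm$. Let $V$ be a dominating component. The connected algebraic subgroups of $G$ are the subproducts, so the hypothesis on $P$ is that of Theorem \ref{general}(2).
\end{proof}

\subsection{The role of the hypotheses}
Theorem \ref{general}(2) assumes nothing about the projection of $V$ to $G$. For cylinders some assumption is needed.

\begin{eg}
Let $G=\Gm^3$, with multiplicative coordinates $w_1,w_2,w_3$, and define $V$ by
\[
2\pi i\,z_2=z_1^2,\qquad w_1=1,\qquad w_3=w_2-1 .
\]
This variety is rotund and $X$ is free. But $e^{z_1}=1$ forces $z_2\in2\pi i\Z$ and so $w_3=0$, and there are no exponential points. Here we are in the decoupled case of \S\ref{sechyp}, with $\beta$ constant.
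\end{eg}

\begin{remark}\label{limit}
When the fibers of $V\to X$ have dimension $m\geq2$, the conditions $w_1=w_0$ and $w_1=w_2$ have codimension $m$, and they can no longer be detected by meromorphic functions on a curve. The method therefore does not treat a surface $X$ in a four-dimensional Lie algebra. To treat all cylindrical hypersurfaces one would also need an analogue of Lemma \ref{sparse} for $X_0$ of dimension greater than one.
\end{remark}

\end{document}
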